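\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem*{TA}{\sc theorem A}
\newtheorem*{TB}{\sc theorem B}
\newtheorem{thm}{\sc theorem}[section]
\newtheorem{pro}[thm]{\sc proposition}
\newtheorem{lem}[thm]{\sc lemma}
\newtheorem{cor}[thm]{\sc corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{\sc definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{\sc remark}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\D}{{\bf D}}
\newcommand{\Sp}{{\bf S}}
\newcommand{\I}{{\bf I}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\id}{{\rm id}}
\newcommand{\pr}{{\rm pr}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\spt}{spt}
\newcommand{\tDiff}{\widetilde{\Diff}}

\begin{document}

\title[Complementary foliations]{Complementary foliations and a universal plug}
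\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the h-principle for pairs of complementary foliations. Every
foliation of dimension $q\ge2$ on a closed connected manifold can be modified
inside one ball so that each concordance class of $\Gamma_q$-structures with
the appropriate normal bundle contains a foliation complementary to it. This
removes the tangencies from Meigniez's theorem on quasi-complementary
foliations. As a consequence, a splitting of the tangent bundle of a closed
manifold is homotopic to an integrable one as soon as each summand separately
is. In dimension $4$, this is always the case.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Complementary foliations}
Let $\FF$ be a foliation of dimension $q$ and codimension $p$ on a manifold
$M$. By a \emph{complement} of $\FF$ we mean a foliation of codimension $q$
that is transverse to $\FF$ at every point. All objects are of class
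$C^\infty$. A complement is a Haefliger $\Gamma_q$-structure with normal bundle
$\tau\FF$ (the vocabulary is recalled in Section~\ref{haefliger_sec}), and we
ask which concordance classes of such structures contain a complement.

It may happen that none does. Take the nontrivial $\Sp^2$-bundle over $\Sp^2$,
foliated by its fibres. A complement would be a flat connection over a simply
connected base, and would trivialize the bundle.

When transversality is not required, the answer is due to Thurston
\cite{thurston_74,thurston_76}; see also \cite{meigniez_17} for $q=1$.

\begin{thm}[Thurston]\label{thurston_thm}
Let $\gamma$ be a $\Gamma_q$-structure on a compact manifold $M$, and let
$\omega:\tau M\to\nu\gamma$ be a bundle epimorphism equal to $d\gamma$ near
$\partial M$. Assume that $q\ge2$ or that $M$ is closed. Then
$(\gamma,\omega)$ is homotopic, rel.\ $\partial M$ and among such pairs, to a
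foliation endowed with its differential.
\end{thm}

Meigniez \cite[Theorem A]{meigniez_21} obtained transversality almost
everywhere. For $q\ge2$, he proved that every $\Gamma_q$-structure with normal
bundle $\tau\FF$ that is a complement near $\partial M$ is concordant to a
\emph{quasi-complementary} foliation. Such a foliation is transverse to $\FF$
outside finitely many ``multifold Reeb components'', each of which contains
tangencies. The example above shows that these cannot be removed by changing
the second foliation alone. Our main result is that a single modification of
$\FF$, made in advance, removes them in all concordance classes.

Note that a plane field $\eta$ complementary to two foliations $\FF$, $\FF'$
provides identifications
\begin{equation}\label{ident_eqn}
\nu\FF\cong\eta\cong\nu\FF',\qquad \tau\FF\cong\tau M/\eta\cong\tau\FF'.
\end{equation}

\begin{TA}
Let $\FF$ be a foliation of dimension $q\ge2$ and codimension $p\ge2$ on a
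compact connected manifold $M$. Let $\GG_0$ be a complement of $\FF$ on an open
neighborhood $V$ of $\partial M$ (take $V=\emptyset$ if $M$ is closed).

Then there are a foliation $\FF'$, and a plane field $\eta$ complementary to
$\FF$ and $\FF'$ and tangent to $\GG_0$ near $\partial M$, such that under the
identifications \eqref{ident_eqn}:
\begin{enumerate}[label=(\roman*)]
\item $\FF'=\FF$ outside a ball embedded in $\Int M$, and $\FF'$ is concordant
to $\FF$ by a concordance supported in this ball;
\item every $\Gamma_q$-structure on $M$ that has normal bundle $\tau\FF$ and
equals $\GG_0$ on $V$ is concordant, rel.\ $\partial M$, to a complement of
$\FF'$.
\end{enumerate}
\end{TA}

\begin{rmk}\label{plug_rmk}
The foliation $\FF'$ is obtained by inserting in $\FF$ finitely many copies of
a \emph{plug} that depends only on $p$ and $q$. The ball can have arbitrarily
small volume. If $M$ is closed, the plugs can be placed in any open set that
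meets all the leaves. If moreover $\FF$ is minimal, one plug, placed anywhere,
is enough.
\end{rmk}

\begin{rmk}
Meigniez's statement also prescribes the homotopy class of the differential.
For a complement this is automatic, since the linear retractions
$\tau M\to\tau\FF'$ form an affine space. For $p=1$ his theorem already gives
complements, so Theorem A holds in that case with $\FF'=\FF$.
\end{rmk}

\begin{rmk}\label{sharp_rmk}
In general one cannot take $\FF'=\FF$, nor even $\tau\FF'$ uniformly close to
$\tau\FF$. Indeed, in the example above, the leaves of such an $\FF'$ are
locally graphs of small slope over the fibres. The fibres being compact and
simply connected, these graphs are global. So $\FF'$ is again a fibration by
spheres over a sphere, and a complement would give $M\cong\Sp^2\times\Sp^2$.

The hypothesis $q\ge2$ cannot be dropped either. Along the boundary of
$\D^2\times\I$, consider a germ of codimension-one foliation that is horizontal
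near $\D^2\times\partial\I$ and has nontrivial monodromy on
$\partial\D^2\times\I$. It extends inside as a $\Gamma_1$-structure
(Theorem~\ref{connect_thm}), but not as a foliation, by the Reeb stability
theorem.
\end{rmk}

\subsection{The h-principle for pairs}
A pair of complementary foliations is the same thing as an integrable
$GL(p,\R)\times GL(q,\R)$-structure. The existence of such pairs is a case of
Calabi's Problem 9 in Hirzebruch's list \cite{hirzebruch_54}. In his report on
that list, Kotschick \cite[Section 3]{kotschick_13} points out the following
question: if two complementary plane fields are separately homotopic to
foliations, can they be made integrable while staying complementary? He notes
that this is unknown already for $p=q=2$, on the $\Sp^2$-bundle above.

Call \emph{formal pair} of type $(p,q)$ a triple $(\gamma_1,\gamma_2,\omega)$
made of a $\Gamma_p$-structure, a $\Gamma_q$-structure and an isomorphism
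$\omega:\tau M\to\nu\gamma_1\oplus\nu\gamma_2$. A \emph{homotopy} of formal
pairs consists of two concordances and a path of isomorphisms. Complementary
foliations $\FF$, $\GG$ define the formal pair $(\FF,\GG,d\FF\oplus d\GG)$,
which we call \emph{genuine}.

\begin{TB}
On a closed manifold, every formal pair, of any type $(p,q)$, is homotopic to a
genuine one. If $p,q\ge2$, the same holds on every compact manifold $M$, rel.\
$\partial M$, for the formal pairs that are genuine near $\partial M$.
\end{TB}

By Remark~\ref{sharp_rmk}, the relative statement needs its restriction on $p$
and $q$. Kotschick's question has a positive answer:

\begin{cor}\label{split_cor}
On a closed manifold, a splitting $\tau M=E_1\oplus E_2$ is homotopic to the
splitting defined by two complementary foliations if and only if each of
$E_1$, $E_2$ is homotopic to an integrable plane field.
\end{cor}

\begin{cor}\label{example_cor}
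Let $M$ be a closed manifold of dimension $n$.
\begin{enumerate}[label=(\roman*)]
\item If $n=4$, every splitting of $\tau M$ is homotopic to an integrable one.
\item If $M$ is parallelizable, it has complementary foliations of dimensions
$p$ and $n-p$, for every $0<p<n$.
\item If $n\ge3$ and $M$ has two everywhere independent vector fields (for
instance if $M=\Sp^{4k+3}$), it has complementary foliations of dimensions $2$
and $n-2$.
\end{enumerate}
\end{cor}

We do not treat systems of three or more foliations. In particular, we do not
decide whether Hardorp's theorem on total foliations of $3$-manifolds
\cite{hardorp_80} has an analogue in higher dimensions.

\subsubsection*{About the proof}
We start from Theorem A$'$ of \cite{meigniez_21}, which gives a complement
outside some holes. Thurston's way of filling a hole
\cite[Section 4]{thurston_74} creates tangencies with a product foliation
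$\FF$. We observe that it creates none if the hole is extended along a loop
where $\FF$ has suitable holonomy (Section~\ref{absorb_sec}). Giving holonomy
to $\FF$ creates holes in $\FF$, which in turn call for holonomy in the
complement. The main new point is that this process closes up: we arrange four
holed blocks in a pinwheel, so that each one supplies the holonomy needed by
the next (Section~\ref{plug_sec}). This yields a plug that can absorb any
number of sufficiently small holes. Finally, every hole is cut into small ones,
and these are connected to a plug (Section~\ref{proof_sec}).

Several devices are borrowed. Our galleries are a variant of Thurston's worm
galleries \cite{thurston_76,meigniez_17}. The cutting of holes is modelled on
Antoine's necklace, and is related to Thurston's ``rolling up'' of holes
\cite{thurston_76}. Commutators with displaced supports are used as in
\cite{epstein_70}, infinitely many disjoint translates of a ball as in
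\cite{mather_71}, and mirror images as in Wilson's plug \cite{wilson_66}. Our
plug plays the part of the overtwisted disk of \cite{bem_15}.

\section{Haefliger structures}\label{haefliger_sec}

We follow \cite[Section 2]{meigniez_21}. A \emph{$\Gamma_q$-structure} $\gamma$
on $M$ is a germ, along the zero section of a vector bundle $\nu\gamma$ of rank
$q$, of a codimension-$q$ foliation transverse to the fibres. Projecting along
this foliation gives the \emph{differential} $d\gamma:\tau M\to\nu\gamma$. A
foliation, together with an identification of its normal bundle with a given
bundle, determines such a structure up to a contractible choice, and we do not
distinguish between them. A complement of $\FF$ is always given the normal
bundle $\tau\FF$.

A \emph{concordance} is a $\Gamma_q$-structure on $M\times\I$ whose normal
bundle is pulled back from a fixed bundle on $M$. It is \emph{rel.\ $Y$} if it
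is constant near $Y$. Structures can be pulled back by arbitrary smooth maps, a
homotopy of maps gives a concordance, and concordances extend from
submanifolds.

The classifying space $B\bar\Gamma_q$ of the structures with trivialized normal
bundle is $(q+1)$-connected \cite{mather_73,thurston_74_2}. By obstruction
theory, this has the following consequence.

\begin{thm}[Mather, Thurston]\label{connect_thm}
Let $N$ be a manifold, $Y\subset N$ a submanifold, and $\nu$ a vector bundle of
rank $q$ on $N$. Assume that $N$ is obtained from $Y$, up to homotopy, by
attaching cells of dimension at most $r$. Let $\gamma$ be a
$\Gamma_q$-structure with normal bundle $\nu$ given near $Y$. If $r\le q+2$,
then $\gamma$ extends over $N$ with normal bundle $\nu$. If $r\le q+1$, any two
such extensions are concordant rel.\ $Y$.
\end{thm}

\section{Holes}\label{holes_sec}

From here to the end of Section~\ref{proof_sec}, the integers $p,q\ge2$ are
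fixed.

\subsection{Caps and holes}
Let $Q$ be a compact manifold. We write $\Diff(Q)$ for the identity component
of the group of diffeomorphisms supported in $\Int Q$. A \emph{path}
$\varphi=(\varphi_t)_{t\in\I}$ in this group starts at the identity and is
stationary near both ends. Homotopy classes of paths form the universal cover
$\tDiff(Q)$. The \emph{suspension} of $\varphi$ is the foliation of
$\Sp^1\times Q$ tangent to the curves $t\mapsto(t,\varphi_t(y))$, where
$\Sp^1=\R/\Z$.

On a product $N\times Q$, the \emph{vertical} foliation is parallel to $Q$ and
the \emph{horizontal} one is parallel to $N$. A \emph{foliated product} over
$N$ is a complement of the vertical foliation that is horizontal near
$N\times\partial Q$. If $N$ is connected, it has a monodromy homomorphism
$\pi_1N\to\tDiff(Q)$. Foliated products given near the three boundary circles
of a pair of pants extend over it if the outer monodromy is the product of the
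two inner ones \cite[Section 3.1]{meigniez_21}.

\begin{dfn}
A \emph{cap} of monodromy $\varphi$ is a $\Gamma_q$-structure $\kappa$ on
$\D^2\times\D^q$, with normal bundle $\tau\D^q$, which is the horizontal
foliation near $\D^2\times\partial\D^q$, and which near
$\partial\D^2\times\D^q$ is the pullback of the suspension of $\varphi$ by the
angular coordinate. It is \emph{essential} if $\varphi_1\ne\id$.
\end{dfn}

\begin{dfn}
Let $\FF$ be a foliation of dimension $q$ and codimension $p$, and $\gamma$ a
$\Gamma_q$-structure with normal bundle $\tau\FF$. A \emph{hole of type
$\kappa$} is an embedded product $H\times\D^q$ on which $\FF$ is vertical and
$\gamma$ is the pullback of $\kappa$. Here the \emph{base} $H$ is
$\Sigma\times\D^2$, for some closed $(p-2)$-manifold $\Sigma$. We call $\gamma$
a \emph{complement with holes} if it is a complement of $\FF$ outside finitely
many disjoint holes.
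\end{dfn}

\begin{thm}[Meigniez]\label{meigniez_thm}
Let $\FF$ be a foliation of dimension $q$ and codimension $p$ on a manifold
without boundary, and let $\kappa$ be an essential cap. Let $\gamma$ be a
$\Gamma_q$-structure with normal bundle $\tau\FF$ which is a complement outside
a compact set. Then a compactly supported concordance turns $\gamma$ into a
complement with holes of type $\kappa$.
\end{thm}

This is \cite[Theorem A$'$(i)]{meigniez_21}, applied on a large compact domain
to the monodromy of $\kappa$. That theorem gives a concordance defined outside
a ``fissure''. The fissure has a neighborhood
$\bar\Sigma\times\D^2\times\D^q$, along which the concordance has the boundary
germ of $\kappa$ \cite[Section 3.1]{meigniez_21}. One fills this neighborhood
with the pullback of $\kappa$, as is done with a particular cap in
\cite[Section 3.2]{meigniez_21}.

\subsection{Cutting a hole into a necklace}

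\begin{lem}\label{necklace_lem}
For every essential cap $\kappa$, there is an essential cap $\kappa^*$ with the
following property. Given a hole $H\times\D^q$ of type $\kappa^*$ and an open
cover of $H$, a concordance supported in the interior of the hole turns the
structure there into a complement with holes $H_i\times\D^q$ of type $\kappa$.
The bases $H_i\subset\Int H$ are disjoint, and each lies in a member of the
cover.
\end{lem}

The fibres $\D^q$ of the new holes may be reparametrized by elements of
$\Diff(\D^q)$.

\begin{proof}
\emph{Definition of $\kappa^*$.} Let $\varphi$ be the monodromy of $\kappa$.
Consider the word
$$w=[\cdots[[x_0,x_1],x_2],\dots,x_p].$$
It becomes trivial when any one of its letters is set equal to $1$. There are
$g_0,\dots,g_p\in\Diff(\D^q)$ such that $w$ is not the identity when evaluated
at $x_j=g_j\varphi_1g_j^{-1}$. Indeed, a diffeomorphism $c\neq\id$ moves some
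ball off itself, and so does not commute with a conjugate of $\varphi_1$
supported in that ball; choose the $g_j$ one after another.

Let $\Delta_0,\dots,\Delta_p\subset\R^2$ be disjoint disks with centres
$z_0,\dots,z_p$. Let $\upsilon$ be a $\Gamma_q$-structure on $\R^2\times\D^q$
which is $(\id\times g_j)_*\kappa$ over $\Delta_j$, and which is elsewhere a
foliated product whose monodromy sends the $j$-th free generator $x_j$ to
$g_j\varphi g_j^{-1}$. Let $\ell$ be a loop that avoids the disks, represents
$w$, and is stationary near its base point. Extend it to a map
$\bar\ell:\D^2\to\R^2$ that depends only on the angle near $\partial\D^2$. Then
$\kappa^*:=(\bar\ell\times\id)^*\upsilon$ is an essential cap.

\emph{Cutting.} Triangulate $H=\Sigma\times\D^2$ finely. In the barycentric
subdivision, give the colour $j$ to the barycentres of the $j$-simplices, and
let $U_j$ be the union of the open stars of the vertices of colour $j$. These
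stars are disjoint, and each lies in a member of the cover. For a simplex
$\sigma$ of the subdivision, put
$$Z_\sigma:=\R^2\setminus\{z_j : \text{no vertex of $\sigma$ has colour }j\}.$$
This space is aspherical, and it contains $Z_{\sigma'}$ for each face $\sigma'$
of $\sigma$.

There is a continuous map $F:H\times\D^2\to\R^2$ which equals $\ell\circ\pr_2$
on $H\times\partial\D^2$ and sends each $\sigma\times\D^2$ into $Z_\sigma$. We
build it by induction on $\dim\sigma$. If $\sigma$ is a vertex, $\ell$ is
null-homotopic in $Z_\sigma$, by the choice of $w$. Otherwise
$\partial(\sigma\times\D^2)$ is a sphere of dimension at least $2$, and the map
extends by asphericity.

For $x=(\varsigma,z)\in\Sigma\times\D^2$, put $f(x):=F(x,z)$. Then
$f=\bar\ell\circ\pr_2$ on $\partial H$, and $f^{-1}(z_j)\subset U_j$. The last
condition is open. So, after a perturbation, we may also assume that $f$ is
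smooth, is transverse to the points $z_j$, and equals $\bar\ell\circ\pr_2$ near
$\partial H$. Over a small disk about $z_j$, the map $f$ is then a trivial
fibration whose total space lies in $U_j\cap\Int H$. Compose $f$ with a
diffeomorphism of $\R^2$, supported away from $\ell$, that expands these small
disks onto the $\Delta_j$.

Now $(f\times\id)^*\upsilon$ is a complement with holes of type $\kappa$, whose
bases are the components of the sets $f^{-1}(\Delta_j)$. The linear homotopy
from $\bar\ell\circ\pr_2$ to $f$ provides the concordance.
\end{proof}

\section{Absorbing a hole}\label{absorb_sec}

\subsection{The model}\label{model_ssec}
Let $A:=\Sp^1\times\D^{q-1}$, with coordinates $(s,a)$. Fix two balls
$J'\subset J$ in the interior of $A\cap\{0<s<1/2\}$, and a function $u(a)$
supported in $\Int\D^{q-1}$, such that the flow
$$R_t(s,a):=(s+tu(a),a)$$
moves $J'$ off itself at time $1$, with $J'\cup R_1(J')\subset\Int J$. We
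identify $J$ with $\D^q$. To a path $\alpha$ in $\Diff(J')$ we associate the
path
$$\varphi(\alpha)_t:=\alpha_t\,R_1\,\alpha_t^{-1}R_1^{-1}$$
in $\Diff(J)$. It coincides with $\alpha$ on $J'$. In $\tDiff(A)$, one has
\begin{equation}\label{factor_eqn}
\varphi(\alpha)=(\alpha R\alpha^{-1})\,R^{-1}.
\end{equation}

Fix two disjoint round disks $D_1,D_2\subset\Int\D^2$, each with polar
coordinates $\rho\in[0,1]$, $\theta\in\R/\Z$. Fix a function $\xi(\rho)\ge0$
with compact support in $(0,1)$ that is positive on $[1/4,3/4]$. Let $X$ be the
vector field on $\D^2$ equal to $\xi(\rho)\partial_\rho$ on $D_1$ and $D_2$,
and to $0$ elsewhere. We also write $X$ for its trivial extension to any
$\Sigma\times\D^2$.

Finally, fix a function $b(s)$ of integral $1$ supported in $(1/2,1)$. For
$\epsilon>0$, let $\FF_\epsilon$ be the foliation of $\D^2\times A$ spanned by
$\partial_s+\epsilon b(s)X$ and the fields $\partial_{a_i}$. It is a flat
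connection over $A$, it is vertical over $J$, and its holonomy is
$\exp(\epsilon X)$. The projection to $A$ identifies $\tau\FF_\epsilon$ with
$\tau A$.

\begin{lem}\label{model_lem}
For every $\alpha$, there is a cap $\kappa(\alpha)$ on $\D^2\times J$, of
monodromy $\varphi(\alpha)$, with the following property. Extend it over
$\D^2\times A$ by the horizontal foliation. Then, for every $\epsilon>0$, it is
concordant rel.\ $\partial(\D^2\times A)$ to a complement $\RR_\epsilon$ of
$\FF_\epsilon$.
\end{lem}

\begin{proof}
Choose a function $\chi(\rho)$ equal to $0$ for $\rho\le2/5$ and to $1$ for
$\rho\ge3/5$. Choose a function $m(\rho,a)\in[0,1]$, with compact support in
$(1/4,3/4)\times\Int\D^{q-1}$, equal to $1$ on $[2/5,3/5]\times\spt u$. On
$D_i\times A$, consider the following version of Thurston's form:
$$\omega^\pm:=(1-m)\,\lambda^\pm+m\,d\rho,\qquad
\lambda^\pm:=ds\mp\chi(\rho)u(a)\,d\theta.$$
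Since $(1-m)\chi'u=0$, on each slice $\{a=\text{constant}\}$ one has
$d\omega^\pm=-(\partial_\rho m)\,d\rho\wedge\lambda^\pm$, hence
$\omega^\pm\wedge d\omega^\pm=0$. Moreover,
\begin{equation}\label{positive_eqn}
\omega^\pm(\partial_s+\epsilon X)=1-m+\epsilon m\xi>0.
\end{equation}
So the equations $\omega^\pm=0$, $da=0$ define a foliation $\QQ^\pm$,
complementary to the one spanned by $\partial_s+\epsilon X$ and the
$\partial_{a_i}$. It is horizontal near $D_i\times\partial A$. Near
$\partial D_i\times A$, it is a foliated product of monodromy $R^{\pm1}$.

Let $\bar b$ be a primitive of $b-1$ on $\Sp^1$, and put
$$\Phi_\epsilon(z,s,a):=\big(\exp(\epsilon\bar b(s)X)(z),s,a\big).$$
This diffeomorphism carries $\partial_s+\epsilon X$ to
$\partial_s+\epsilon bX$ and preserves the $\partial_{a_i}$. It preserves each
horizontal leaf, and it is the identity near $\partial D_i\times A$. Hence
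$(\Phi_\epsilon)_*\QQ^\pm$ is a complement of $\FF_\epsilon$ with the same
boundary germ as $\QQ^\pm$. Also, $\id\times\alpha_1$ preserves $\FF_\epsilon$,
because $\FF_\epsilon$ is vertical over $J$. Define
$$\RR_\epsilon:=(\id\times\alpha_1)_*(\Phi_\epsilon)_*\QQ^+\ \text{ over }D_1,
\qquad \RR_\epsilon:=(\Phi_\epsilon)_*\QQ^-\ \text{ over }D_2.$$
The monodromies over $\partial D_1$ and $\partial D_2$ are
$\alpha R\alpha^{-1}$ and $R^{-1}$. Over the remaining pair of pants,
$\FF_\epsilon$ is vertical. By \eqref{factor_eqn}, we can extend $\RR_\epsilon$
there by a foliated product, independent of $\epsilon$, which is the suspension
of $\varphi(\alpha)$ near $\partial\D^2\times A$.

As $\epsilon$ varies, $\RR_\epsilon$ moves by an isotopy which, near the
boundary, preserves each leaf. The identification of its normal bundle with
$\tau A$ varies smoothly, and is constant near the boundary. So all the
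$\RR_\epsilon$ are concordant rel.\ boundary.

It remains to find the cap. Put $N:=\D^2\times(A\setminus\Int J)$ and
$Y:=N\cap\partial(\D^2\times A)$. The $(q+2)$-manifold $N$ is connected and
$Y\ne\partial N$, so $N$ is obtained from $Y$ by attaching cells of dimension
at most $q+1$. Near $Y$, the foliation $\RR_1$ is horizontal. By
Theorem~\ref{connect_thm} and the extension of concordances, $\RR_1$ is
concordant rel.\ $\partial(\D^2\times A)$ to a structure that is horizontal
near $N$. Its restriction to $\D^2\times J$ is the required cap.
\end{proof}

\subsection{Absorption along a loop}

\begin{pro}\label{absorb_pro}
Let $W$ be a connected orientable $q$-manifold without boundary, containing an
embedded copy of $J$. Let $E\to W$ be a bundle with fibre $H=\Sigma\times\D^2$,
let $\FF$ be a flat connection on it, and let $\gamma$ be a
$\Gamma_q$-structure on $E$ with normal bundle $\tau\FF$. Assume that:
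\begin{enumerate}
\item the part of $E$ over $J$ is a hole $H\times J$ of type $\kappa(\alpha)$,
and elsewhere $\gamma$ is the foliation by the fibres;
\item for some $\epsilon>0$, the diffeomorphism $\exp(\epsilon X)$ of $H$
generates the holonomy group of $\FF$, and is the holonomy along some embedded
circle of $W$.
\end{enumerate}
Then a concordance with compact support in $\Int E$ turns $\gamma$ into a
complement of $\FF$.
\end{pro}

\begin{proof}
Embed $A$ in $W$ as a tubular neighborhood of the circle, so that the holonomy
in the direction of $s$ is $\exp(\epsilon X)$. Since $q\ge2$, we can compose
with a reflection of $\D^{q-1}$ to give this embedding either orientation. By
the disk theorem \cite{palais_60}, after an isotopy it restricts on $J$ to the
given embedding.

The flat bundles $E\vert A$ and $\Sigma\times(\D^2\times A,\FF_\epsilon)$ are
identified over $J$ and have the same holonomy. So parallel transport extends
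the identification over $A$. In these coordinates, $\gamma$ is the pullback of
the cap $\kappa(\alpha)$ extended horizontally. Pull back the concordance of
Lemma~\ref{model_lem}.
\end{proof}

We shall also use this section with $p$ and $q$ exchanged.

\section{The plug}\label{plug_sec}

On $\R^p\times\R^q$, the \emph{standard pair} is (vertical, horizontal).

\subsection{The pinwheel}

\begin{pro}\label{pinwheel_pro}
There is a ball $B\subset\R^p$ such that for every $\beta\in\Diff(B)$, there
are on $\R^p\times\R^q$ a pair $(\FF,\GG)$ of complementary foliations, with
$\dim\FF=q$, and a plane field $\eta$, with the following properties.
\begin{enumerate}
\item Outside a compact set, the pair is standard and $\eta$ is horizontal.
\item $\eta$ is complementary to $\FF$ and to the vertical foliation.
\item There is a compact set $Z\subset\R^q$, with connected complement, such
that on $B\times(\R^q\setminus Z)$ the foliation $\GG$ is horizontal and $\FF$
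is a flat connection over $\R^q\setminus Z$. Its holonomy group is generated by
$\beta$, which is the holonomy along an embedded circle.
\end{enumerate}
\end{pro}

\begin{proof}
\emph{The data.} Place in $\R^p$ two disjoint copies $J_0$, $J_1$ of the
$p$-dimensional ball $J$ of Subsection~\ref{model_ssec}, with their smaller
balls $J_0'$, $J_1'$. In $\Int J_i'$, choose a flat $(p-1)$-disk, and a tubular
neighborhood $H_i=\Sp^{p-2}\times\D^2$ of its boundary, framed by the disk. The
Pontryagin--Thom construction for this disk gives a smooth map
$$\theta_i:\R^p\setminus\Int H_i\to\Sp^1$$
which is the angular coordinate of $\D^2$ near $\partial H_i$, and which is $0$
outside a small compact neighborhood of the union of $H_i$ with the disk.
Choose $B\subset\Int J_0'$ disjoint from this neighborhood.

Let $\alpha^i$ be a path in $\Diff(J_i')$ which follows the flow of $X$ on
$H_i$ from time $0$ to time $1$, which for $i=0$ goes from $\id$ to $\beta$ on
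$B$, and which is the identity elsewhere. Put $\varphi^i:=\varphi(\alpha^i)$, a
path in $\Diff(J_i)$. It preserves $H_i$, and
\begin{equation}\label{holonomy_eqn}
\varphi^i_1\vert H_i=\exp X,\qquad \varphi^0_1\vert B=\beta.
\end{equation}
Make the same choices in $\R^q$, omitting $B$, and denote them by $\hat J_i$,
$\hat H_i$, $\hat\theta_i$, $\hat\varphi^i$.

\emph{A pair with holes.} We alter the standard pair in the four disjoint
blocks $J_i\times\hat J_k$.
\begin{itemize}
\item In $J_i\times\hat J_i$, replace the horizontal foliation by the pullback,
under $\theta_i\times\id$, of the suspension of $\hat\varphi^i$. This leaves a
hole $H_i\times\hat J_i$.
\item In $J_i\times\hat J_{1-i}$, replace the vertical foliation by the
pullback, under $\id\times\hat\theta_{1-i}$, of the suspension of $\varphi^i$.
This leaves a hole $J_i\times\hat H_{1-i}$.
\end{itemize}
Call $(\FF^0,\GG^0)$ the result, and fill its holes by the caps of
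Lemma~\ref{model_lem}. In each block, one foliation is unchanged and the other
is a foliated product. So $\FF^0$ and $\GG^0$ are complementary outside the
holes.

\emph{Absorbing the holes.} For $i=0,1$, put
$$E_i:=H_i\times(\R^q\setminus\hat H_{1-i}),\qquad
\hat E_i:=(\R^p\setminus H_i)\times\hat H_i.$$
These four sets are pairwise disjoint. Indeed, the first coordinate separates
$E_0$ from $E_1$, and $E_i$ from $\hat E_i$; the second one separates
$\hat E_0$ from $\hat E_1$, and $E_i$ from $\hat E_{1-i}$.

The set $E_i$ contains the hole $H_i\times\hat J_i$ of $\GG^0$ and meets no
other hole. On the rest of $E_i$, the foliation $\GG^0$ is horizontal. On
$E_i$, the foliation $\FF^0$ is a flat connection over
$\R^q\setminus\hat H_{1-i}$. By \eqref{holonomy_eqn}, its holonomy along a loop
is $\exp(kX)$, where $k$ is the degree of $\hat\theta_{1-i}$ on the loop; and
$k=1$ for a meridian of $\hat H_{1-i}$. So Proposition~\ref{absorb_pro} turns
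$\GG^0$, inside $E_i$, into a complement of $\FF^0$.

Symmetrically, $\hat E_i$ contains the hole $J_{1-i}\times\hat H_i$ of $\FF^0$
and meets no other hole. On the rest of $\hat E_i$, the foliation $\FF^0$ is
vertical. On $\hat E_i$, the foliation $\GG^0$ is a flat connection over
$\R^p\setminus H_i$, with holonomy $\exp X$ along a meridian of $H_i$. So the
same proposition, with $p$ and $q$ exchanged, turns $\FF^0$, inside $\hat E_i$,
into a complement of $\GG^0$.

These four modifications have disjoint compact supports. Together they give a
complementary pair $(\FF,\GG)$.

Let $\eta$ be $\tau\GG^0$ outside the two holes of $\GG^0$, and extend it into
them as a plane field complementary to the vertical foliation. In these holes
$\FF$ is vertical, and outside them $\FF$ is complementary to $\GG^0$. This
gives (1) and (2).

Finally, put $Z:=\hat H_0\cup\hat H_1$. The set $B\times(\R^q\setminus Z)$ is
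disjoint from the $E_i$ and the $\hat E_i$, and $\theta_0=0$ on $B$. So (3)
follows from \eqref{holonomy_eqn}, with a meridian of $\hat H_1$ as the circle.
\end{proof}

\subsection{Combs}
Let $B_0$ be a $p$-ball. There are countably many closed $(p-2)$-manifolds
$\Sigma$ up to diffeomorphism, and spaces of embeddings are separable. So we
can fix a sequence of embeddings
$$e_n:\Sigma_n\times\D^2\to\Int B_0\qquad(n\ge1)$$
such that every embedding $\Sigma\times\D^2\to\Int B_0$ is the $C^\infty$ limit
of a subsequence. Let $X_n$ be the vector field $(e_n)_*X$, extended by $0$
over $B_0$.

Let $S:=[0,\infty)\times\D^{q-1}$. For each $n\ge1$, glue to $S$ a copy $T_n$
of $\Sp^1\times\D^{q-1}$, by boundary connected sum along a disk in
$(n,n+1)\times\partial\D^{q-1}$. Call $C$ the resulting manifold.

\begin{dfn}
A \emph{comb} is a flat bundle over $C$ with fibre $B_0$, trivialized over $S$,
whose holonomy around $T_n$ is $\exp(\epsilon_nX_n)$ for some $\epsilon_n>0$.
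Its \emph{spine} is $B_0\times S$, and its \emph{gate} is
$B_0\times0\times\D^{q-1}$. Its $n$-th \emph{tail} is the part lying over
$(n,\infty)\times\D^{q-1}$ and over the $T_k$ with $k\ge n$.
\end{dfn}

\begin{pro}\label{plug_pro}
On $\Pi:=\D^p\times\D^q$, there are complementary foliations $\FF_\Pi$,
$\GG_\Pi$ and a plane field $\eta_\Pi$ such that:
\begin{enumerate}
\item near $\partial\Pi$ the pair is standard and $\eta_\Pi$ is horizontal, and
everywhere $\eta_\Pi$ is complementary to $\FF_\Pi$ and to the vertical
foliation;
\item under the identifications \eqref{ident_eqn} given by $\eta_\Pi$, the
foliations $\FF_\Pi$ and $\GG_\Pi$ are concordant rel.\ $\partial\Pi$ to the
vertical and horizontal ones, respectively;
\item a comb is embedded in $\Pi$, so that $\FF_\Pi$ is its flat connection and
$\GG_\Pi$ is its foliation by fibres. It meets $\partial\Pi$ exactly along its
gate, which is the product of a ball $B_0\subset\Int\D^p$ with a disk of
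$\partial\D^q$.
\end{enumerate}
\end{pro}

\begin{proof}
Place $B_0$ in the interior of the ball $B$ of Proposition~\ref{pinwheel_pro}.
Choose $g\in\Diff(B)$ such that the balls $B_n:=g^n(B_0)$, $n\ge0$, are
disjoint and converge to a point. Choose $\epsilon_n>0$ so small that
$\sum_{n\ge1}\epsilon_n(g^n)_*X_n$ converges in the $C^\infty$ topology, and
let $\psi$ be the time-one map of this vector field. Then $\psi$ preserves each
$B_n$, and
\begin{equation}\label{psi_eqn}
g^{-n}\psi g^n\vert B_0=\exp(\epsilon_nX_n)\qquad(n\ge1).
\end{equation}
Apply Proposition~\ref{pinwheel_pro} to $g$ and to $\psi$. Translate the second
pinwheel along $\R^q$, so that the two are supported over disjoint balls of
$\R^q$, and superpose them. Use coordinates $(x,y)\in\R^p\times\R^q$ for which
the result is supported in the quadrant $\{x_1>0,\ y_1>0\}$.

Now pull back the pair and the plane field by the map that replaces $x_1$ by
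$x_1^2$ and $y_1$ by $y_1^2$. This is a product diffeomorphism on each open
quadrant, and the result extends by the standard pair across the hyperplanes
$x_1=0$ and $y_1=0$. Restricting to a large product of balls, we obtain
$\FF_\Pi$, $\GG_\Pi$, $\eta_\Pi$ satisfying (1).

(2) The normal bundle of $\FF_\Pi$ is trivialized by $dx:\eta_\Pi\to\R^p$. With
this trivialization, $\FF_\Pi$ is the pullback, under $y_1\mapsto y_1^2$, of a
$\Gamma_p$-structure that is the vertical foliation outside a compact subset of
$\{y_1>0\}$. Pull back instead by $y_1\mapsto y_1^2+t$, for $t$ going from $0$
to a large value. This is a concordance from $\FF_\Pi$ to the vertical
foliation, supported in $\Int\Pi$ if $\Pi$ is large. The normal bundle of
$\GG_\Pi$ is identified with the vertical bundle $\R^q$, in a way that is
compatible with the fold $x_1\mapsto x_1^2$. So the same argument applies to
$\GG_\Pi$, with $x_1\mapsto x_1^2+t$.

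(3) We work in the positive quadrant, where the folding is only a change of
coordinates. Let $\mu_g$, $\mu_\psi$ be the circles given by
Proposition~\ref{pinwheel_pro}(3). Join $\mu_g$ to $\mu_\psi$ and to
$\partial\D^q$ by two disjoint arcs that avoid the sets $Z$, and thicken this
graph to a domain $N\subset\D^q$. On $B\times N$, the foliation $\GG_\Pi$ is
horizontal and $\FF_\Pi$ is a flat connection. Each pinwheel has cyclic
holonomy, so the arcs can be chosen in such a way that the two free generators
of $\pi_1N$ have holonomies $g$ and $\psi$.

Let $\tilde N\to N$ be the infinite cyclic covering that unwinds $\mu_g$. It is
a thickened line, which carries in each period a copy of the thickened circle
$\mu_\psi$ and a copy of the arc going to $\partial\D^q$. Embed $C$ in
$\tilde N$ as follows: $S$ runs along this arc in the period $0$, and then
along the line; and $T_n$ is the copy of $\mu_\psi$ in the period $n$. By
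\eqref{psi_eqn}, the ball $B_0$ spans over $C$ a flat subbundle which is a
comb. The part of this comb in the period $n$ is mapped to the subbundle with
fibre $B_n$ over $N$ cut across $\mu_g$. The $B_n$ are disjoint and accumulate
only at a point outside all of them. So the comb is embedded in $B\times N$.
\end{proof}

\section{Proof of Theorem A}\label{proof_sec}

\subsection{Inserting the plugs}
A \emph{box} is a copy of $\D^p\times\D^q$ embedded in $\Int M$, on which $\FF$
is vertical. Choose a compact set $K\subset\Int M$ whose interior contains
$M\setminus V$. Call a box, or a foliation chart, \emph{admissible} if either
it lies in $\Int K$, or it lies in $V$ and $\GG_0$ is horizontal on it.

\begin{lem}\label{boxes_lem}
There are finitely many disjoint admissible boxes $\Pi_j$ such that every leaf
of $\FF\vert\Int M$ that meets $K$ meets the subset $\Int B_0\times\D^q$ of
some $\Pi_j$.
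\end{lem}

\begin{proof}
Cover $K$ by finitely many sets $P'\times Q$, where $P\times Q$ is an
admissible open chart and $P'\subset P$ is compact. We choose disjoint compact
transverse disks, one chart after another.

For $x\in P'$, the plaque $x\times Q$ meets the disks already chosen in a
discrete set. So there are a ball $D_x\subset P$ centred at $x$ and a point
$y_x\in Q$ such that $D_x\times y_x$ avoids them. Cover $P'$ by the interiors
of finitely many of the concentric balls $\frac12D_x$. Perturb the
corresponding points $y_x$ to make them distinct, and add the disks
$D_x\times y_x$ to the collection.

At the end, thicken all the disks vertically into disjoint boxes, parametrized
so that $B_0$ corresponds to $\frac12D_x$.
\end{proof}

Let $\FF'$ be $\FF_\Pi$ in each $\Pi_j$, and $\FF$ elsewhere. Let $\eta$ be
$\eta_\Pi$ in each $\Pi_j$ and $\tau\GG_0$ near $\partial M$, and extend it as
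a plane field complementary to $\FF$. Since $M$ is connected, we can join the
boxes by thin tubes and enclose them in one ball. Part (i) of Theorem A follows
from Proposition~\ref{plug_pro}(2).

The boxes can be as thin as we like. For closed $M$, the proof of the lemma
only requires the sets $P'\times Q$ to meet all the leaves. This accounts for
Remark~\ref{plug_rmk}.

\subsection{Producing the holes}
Fix a path $\alpha$ in $\Diff(J')$ with $\alpha_1\ne\id$. Using
Lemmas~\ref{model_lem} and~\ref{necklace_lem}, define three essential caps:
$$\kappa_2:=\kappa(\alpha),\qquad\kappa_1:=\kappa_2^*,\qquad
\kappa_0:=\kappa_1^*.$$

Let $\gamma$ be as in (ii). We shall change it by successive concordances
supported in $\Int M$, keeping the name $\gamma$.

First make $\gamma$ horizontal near each box contained in $\Int K$. Boxes being
contractible, this is achieved by a concordance supported in $\Int K$ and away
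from the other boxes (Theorem~\ref{connect_thm}). On the other boxes, $\gamma$
is already horizontal. Now $\gamma$ is a complement of $\FF$ outside a compact
subset of $\Int K\setminus\bigcup\Pi_j$. Apply Theorem~\ref{meigniez_thm} in
this open set, with the cap $\kappa_0$. Then replace the horizontal foliation
by $\GG_\Pi$ in each box, which is a concordance by
Proposition~\ref{plug_pro}(2).

Thus $\gamma$ is a complement of $\FF'$ with holes of type $\kappa_0$, lying in
$K$ and disjoint from the boxes. On each comb, $\gamma$ is the foliation by the
fibres.

\subsection{Galleries}
Put $\hat S:=[-1,\infty)\times\D^{q-1}\supset S$, and fix an embedding of
$\D^q$ in the interior of $\hat S\setminus S$.

\begin{dfn}
Let $H\times\D^q$ be a hole and $U\subset H$. A \emph{gallery} over $U$ is an
embedding of $U\times\hat S$ in $\Int M$, on which $\FF'$ is vertical, such
that:
\begin{itemize}
\item on $U\times\D^q$, it is the inclusion into the hole;
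\item on $U\times S$, it is the inclusion into the spine of one of the combs,
for some identification of $U$ with a subset of $\Int B_0$;
\item the rest of its image avoids all holes and all boxes.
\end{itemize}
\end{dfn}

No condition is put on $\gamma$ along a gallery, and different galleries may
intersect.

\begin{lem}\label{gallery_lem}
Every point $x$ of the base of a hole has a neighborhood over which there is a
gallery.
\end{lem}

\begin{proof}
Let $L$ be the leaf of $\FF\vert\Int M$ containing $x\times\D^q$. By
Lemma~\ref{boxes_lem}, $L$ meets some gate over a point of $\Int B_0$. The
holes and the boxes meet $L$ in a family of disjoint closed $q$-disks, which is
locally finite in $L$. Since $q\ge2$, there is an embedded arc in $L$ from
$x\times\partial\D^q$ to the gate whose interior avoids all these disks.

Thicken the union of $x\times\D^q$ and the arc to a $q$-disk in $L$, attached
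to the gate. This disk is simply connected, so it has a foliated product
neighborhood. The product structure can be chosen to extend the given ones on
the hole and on the spine. Its restriction to a small neighborhood of $x$,
followed by the spine, is a gallery.
\end{proof}

Apply Lemma~\ref{necklace_lem} to each hole, with the cover given by
Lemma~\ref{gallery_lem}. The new holes produced by one old hole have disjoint
bases, so the galleries restrict to galleries for them. We have reached the
following situation.
\begin{itemize}
\item[$(*)$] \emph{$\gamma$ is a complement of $\FF'$ with holes of type
$\kappa_1$, disjoint from the boxes. Each hole has a gallery over its whole
base. On some tail of each comb, $\gamma$ is the foliation by the fibres.}
\end{itemize}

\subsection{Removing the holes}
We show that one hole can be removed by a concordance, keeping $(*)$ for the
other ones. Part (ii) of Theorem A then follows by induction.

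Let $H\times\D^q$ be a hole. By means of its gallery, regard $H$ as a subset of
$\Int B_0$, and $H\times\hat S$ as a subset of $M$. On
$H\times(\hat S\setminus\D^q)$, the structure $\gamma$ is a complement. It is
horizontal near $H\times\partial\D^q$ on the side of the hole, and it is the
foliation by the fibres on the $n_0$-th tail of the comb, for some $n_0$.

\emph{Straightening.} Let $O_\infty:=(n_0,\infty)\times\Int\D^{q-1}$. Let $O$
be the union of $O_\infty$ with a connected, relatively compact, open subset of
$\Int\hat S$ which contains $\D^q$ and meets $O_\infty$.

Fix $x\in H$, and a small neighborhood $U$ of $x$ which is convex in a chart of
$H$. For $x'\in U$ and $y\in O\setminus\D^q$, lift the segment from $x$ to $x'$
into the leaf of $\gamma$ through $(x,y)$, and call $\iota(x',y)$ the endpoint
of the lift. If $U$ is small enough, all these lifts exist: they are horizontal
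for $y\in O_\infty$, and the other points $y$ form a relatively compact set.
Extend $\iota$ by the identity on $U\times\D^q$. We obtain an embedding
$$\iota:U\times O\to H\times\hat S$$
which preserves the first coordinate and is the identity over
$\D^q\cup O_\infty$. In the coordinates given by $\iota$, the foliation $\FF'$
is vertical, and $\gamma$ is horizontal outside the hole.

\emph{Cutting and adjusting.} Apply Lemma~\ref{necklace_lem} to the cover of
$H$ by these sets $U$. The hole is replaced by holes $H_i\times\D^q$ of type
$\kappa_2$, whose bases are disjoint. Each $H_i$ lies in one of the sets $U$,
and we call $\iota_i$ the corresponding embedding.

Each $H_i$ is the image of an embedding $f_i:\Sigma\times\D^2\to\Int H$. Choose
distinct integers $n_i>n_0$ such that $e_{n_i}$ is very close to $f_i$. By
isotopy extension, there is an $h\in\Diff(H)$, close to the identity, such that
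$h\circ f_i=e_{n_i}$ for all $i$. Push $\gamma$ forward by $h\times\id$ inside
$H\times\D^q$. This map preserves $\FF'$, and it preserves $\gamma$ near the
boundary of $H\times\D^q$. The change is thus a concordance supported in the
interior of $H\times\D^q$. So we may assume that $f_i=e_{n_i}$.

\emph{Absorbing.} Let $W_i$ be the union of $O$ with the interior of
$([n_i,n_i+1]\times\D^{q-1})\cup T_{n_i}$. It is a connected orientable
$q$-manifold. The holonomy of the comb around $T_{n_i}$ is
$\exp(\epsilon_{n_i}X_{n_i})$. It preserves $H_i$, and in the coordinates
$e_{n_i}$ it induces $\exp(\epsilon_{n_i}X)$ there. Hence
$\iota_i(H_i\times O)$ extends over $T_{n_i}$, inside the comb, to a flat
bundle $E_i\to W_i$ with fibre $H_i$. This bundle satisfies the hypotheses of
Proposition~\ref{absorb_pro}.

The sets $E_i$ are pairwise disjoint, since the bases $H_i$ are disjoint and
the integers $n_i$ are distinct. They avoid the other holes of type $\kappa_1$.
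So we can apply Proposition~\ref{absorb_pro} in all of them, and the holes
$H_i\times\D^q$ disappear.

These concordances have compact supports in the $E_i$. Therefore they miss a
later tail of the comb in use, and they miss the other combs. The remaining
galleries are still galleries, because $\FF'$ has not changed. Thus $(*)$ still
holds, with one hole less. Theorem A is proved.\qed

\section{Proof of Theorem B as a corollary of A}

Let $(\gamma_1,\gamma_2,\omega)$ be a formal pair, with
$\omega=\omega_1\oplus\omega_2$. We may assume that $M$ is connected. Note that
a homotopy of $\omega_1$, or of $\omega_2$, among epimorphisms lifts to a
homotopy of $\omega$ among isomorphisms.

\subsection{The case $p,q\ge2$}
By Theorem~\ref{thurston_thm}, we may assume that $\gamma_1$ is a foliation
$\FF$ and that $\omega_1=d\FF$. Then $\omega_2\vert\tau\FF$ is an isomorphism,
which we use to identify $\nu\gamma_2$ with $\tau\FF$. Near $\partial M$, the
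structure $\gamma_2$ is a complement $\GG_0$ of $\FF$.

Theorem A gives $\FF'$, $\eta$, and a complement $\GG$ of $\FF'$, such that
$\FF'$ and $\GG$ are concordant rel.\ $\partial M$ to $\FF$ and $\gamma_2$.
Under \eqref{ident_eqn}, the two normal bundles are $\eta$ and $\tau M/\eta$.
Let $\pi:\tau M\to\tau M/\eta$ be the projection. Join by linear segments the
isomorphisms
$$d\FF\oplus\omega_2,\qquad d\FF\oplus\pi,\qquad d\FF'\oplus\pi,\qquad
d\FF'\oplus d\GG.$$
The three segments consist of isomorphisms, because $\omega_2=\pi$ on
$\tau\FF$, $d\FF=d\FF'$ on $\eta$, and $\pi=d\GG$ on $\tau\FF'$. They are
constant near $\partial M$. So the given formal pair is homotopic to the
genuine pair $(\FF',\GG)$.

\subsection{The case of a closed manifold and $\min(p,q)=1$}
By symmetry, assume that $q=1$. By Theorem~\ref{thurston_thm}, we may assume
that $\gamma_2$ is a foliation $\GG$ and that $\omega_2=d\GG$. The line field
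$\ker\omega_1$ is tangent to a foliation $\FF$ complementary to $\GG$, and
$\omega_1$ identifies $\nu\FF$ with $\nu\gamma_1$. Since $\dim M=p+1$,
Theorem~\ref{connect_thm} shows that $\FF$ is concordant to $\gamma_1$. This
proves Theorem B.\qed

\subsection{The corollaries}
By Theorem B, a splitting $\tau M=E_1\oplus E_2$ on a closed manifold is
homotopic to an integrable one as soon as each summand is the normal bundle of
a Haefliger structure. If $E_1$ is homotopic to an integrable plane field, then
$E_2$ is isomorphic to the normal bundle of a foliation, and likewise with the
summands exchanged. This proves Corollary~\ref{split_cor}, whose other
implication is trivial.

A flat vector bundle, in particular a trivial bundle or a line bundle, is the
normal bundle of a Haefliger structure. By Theorem~\ref{connect_thm}, so is
every bundle of rank at least $n-2$ on an $n$-manifold. These two facts give
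the three parts of Corollary~\ref{example_cor}.\qed

\end{document}
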